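# The Buchsbaum–Eisenbud–Horrocks conjecture in codimension five and for almost complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Buchsbaum–Eisenbud–Horrocks conjecture predicts that a nonzero module of codimension $c$ and finite projective dimension has $j$-th Betti number at least $\binom cj$. It has been known for $c\le 4$ since the 1980s. We prove it for $c=5$, for all modules over a regular local ring in which $6$ is a unit. In every codimension and characteristic, we prove it for almost complete intersections, for graded algebras with pure resolutions, and for Cohen–Macaulay modules with a pure resolution having at most one nonlinear differential.

## 1. Introduction

Let $R$ be a Noetherian local ring or a standard graded polynomial ring. Let $M\neq 0$ be a finitely generated module of finite projective dimension, graded in the second case, with minimal free resolution $(F,\partial)$. Put
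$$\beta_j=\operatorname{rank}F_j,\qquad r_j=\operatorname{rank}\partial_j,\qquad c=\operatorname{ht}\operatorname{ann}M,$$
so that $\beta_j=r_j+r_{j+1}$. The conjecture of Buchsbaum–Eisenbud [BE] and Horrocks [Ha, Problem 24] is
$$\beta_j\ge\binom cj\qquad\text{for all }j.\tag{BEH}$$
Its *strong form* asserts that $r_{j+1}\ge\binom{c-1}{j}$.

### Previous results

- (BEH) holds for $c\le4$ [EG2]. The general lower bound for individual syzygies is the Evans–Griffith syzygy theorem, $r_j\ge j$ for $j<\operatorname{pd}M$ [EG1].
- The summed inequality $\sum\beta_j\ge2^c$ was proved by Walker [W] and, in characteristic two, by VandeBogert–Walker [VW].
- (BEH) holds for multigraded modules [Ch, Sa], for ideals in the linkage class of a complete intersection [HU], and for modules killed by $\mathfrak m^2$ [Cg]. Erman [Er] used Boij–Söderberg theory to prove it for graded modules whose regularity is small compared with the degrees of their relations. Boocher–Wigglesworth [BW] sharpened his bounds.
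- For almost complete intersections, Dugger [D] proved partial binomial bounds and the summed inequality. It was not known whether an ideal of height five can have Betti numbers $(1,6,9,10,12,6)$; see [BG, §2].
- Boocher–Huang–Wolf [BHW] recently proved the case $c=5$ for Gorenstein algebras with pure resolutions. They record the conjecture as open for every $c\ge5$.

### New results

**Theorem 1.** *Let $R$ be a regular local ring in which $6$ is a unit. Every finitely generated $R$-module of codimension $5$ satisfies*
$$(\beta_0,\dots,\beta_5)\ \ge\ (1,5,10,10,5,1)\quad\text{termwise}.$$

By localization, the same holds for graded modules over a polynomial ring of characteristic other than $2$ and $3$.

**Theorem 2.** *Let $R$ be any Noetherian local ring, and let $I$ be a proper ideal of height $c$ generated by $c+1$ elements. If $R/I$ has finite projective dimension, or if $R$ is Cohen–Macaulay, then $\beta_j(R/I)\ge\binom cj$ for all $j$.*

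Erman [Er] points out that his method stops because some pure Betti diagrams violate (BEH) numerically. The next two theorems show that large families of such diagrams do not come from modules. Here $S$ is a polynomial ring over any field.

**Theorem 3.** *Let $I\subset S$ be a homogeneous ideal of height $c\geq 1$. Suppose that each of $F_1,\dots,F_c$ in the minimal resolution of $S/I$ is generated in a single degree. Then $S/I$ satisfies the strong form of (BEH).*

In particular, the Gorenstein Betti table of codimension $15$ asked about in [BHW, §1] does not occur.

**Theorem 4.** *Let $M$ be a graded Cohen–Macaulay $S$-module of codimension $n$ with a pure resolution of type*
$$(0,1,\dots,a,\ a+1+N,\dots,n+N),\qquad 0\le a<n,\quad N\ge0 .$$
*Then $\beta_0\ge\binom{N+a}{a}$, and this bound is sharp. Moreover, $M$ satisfies the strong form of (BEH).*

We do not prove the conjecture in general. In codimension five, we do not obtain the strong form, and we do not treat residue characteristics $2$ and $3$.

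### Method

For Theorem 1 we study the middle syzygy as a vector bundle on the punctured spectrum. Its exterior square shows that $r_3\ge4$, which up to duality leaves only the case $(r_2,r_3)=(5,4)$. The relation $\psi^2\psi^3=\psi^3\psi^2$ between Adams operations gives an identity for all bundles of rank four. This identity bounds the growth of the homology of $F,\Lambda^2F,\Lambda^3F$ from above, while $r_2=5$ gives an incompatible bound from below.

Adams operations on complexes with support are due to Gillet–Soulé [GS]. Their application to Betti numbers is Walker's idea [W], and the proof of Theorem 4 is a refinement of his argument to a single internal degree.

We write $\ell$ for length. Betti numbers do not increase under localization. In Theorems 1 and 2 we may therefore localize at a minimal prime of $M$ of height $c$, and assume that $M$ has finite length and $\dim R=c$.

## 2. Almost complete intersections

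**Proposition 2.1.** *Let $R$ be a Cohen–Macaulay local ring of dimension $c$, and let $M$ have finite length. Let $f_1,\dots,f_c,g\in\operatorname{ann}M$, where $f_1,\dots,f_c$ is a system of parameters. Then*
$$\binom cj\,\ell(M)\ \le\ \beta_j(M)\,\ell\big(R/(f_1,\dots,f_c,g)\big).$$

*Proof.* Put $N=R/(f_1,\dots,f_c)$. The Koszul resolution of $N$ gives $\operatorname{Tor}_j^R(M,N)\cong M^{\binom cj}$. Computing with $F$ instead, this module is a quotient of the submodule $Z$ of cycles in $W=F_j\otimes N$. It is killed by $g$, so it is a quotient of $Z/gZ$.

The kernel and cokernel of an endomorphism of a module of finite length have the same length. Hence
$$\binom cj\ell(M)\le\ell(Z/gZ)=\ell(0:_Zg)\le\ell(0:_Wg)=\ell(W/gW)=\beta_j\,\ell(N/gN).\qquad\square$$

The inequality without $g$ is classical.

*Proof of Theorem 2.* Localize as above. If $R/I$ has finite projective dimension, the New Intersection Theorem [Ro] gives $\dim R\le\operatorname{pd}R/I=\operatorname{depth}R$. So $R$ is Cohen–Macaulay in both cases. By prime avoidance we can write $I=(f_1,\dots,f_c,g)$ with $f_1,\dots,f_c$ a system of parameters. Apply Proposition 2.1 to $M=R/I$ and cancel $\ell(R/I)$. $\square$

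## 3. Bundles on the punctured spectrum

In §§3–4, $(R,\mathfrak m)$ is a regular local ring of dimension $5$ in which $6$ is a unit, and $U=\operatorname{Spec}R\setminus\{\mathfrak m\}$. Since $R$ is factorial, every line bundle on $U$ is trivial.

### 3.1. Exterior powers of complexes

A *free complex* is a bounded, homologically graded complex $X$ of finitely generated free modules. We write $X^*=\operatorname{Hom}(X,R)$, $(\Sigma X)_i=X_{i-1}$ and $\operatorname{rk}X=\sum(-1)^i\operatorname{rank}X_i$. If the homology has finite length, we put $\chi(X)=\sum(-1)^i\ell H_i(X)$.

The symmetric group $\mathfrak S_k$ acts on $X^{\otimes k}$ with the Koszul sign rule. For $k\le4$, let $S^kX$ and $\Lambda^kX$ be the summands cut out by the symmetrizing and antisymmetrizing idempotents. These functors preserve homotopy equivalences and commute with localization and duality.

Let $X\subset Y$ be a degreewise split inclusion of free complexes with quotient $C$, and let $k\le3$. We use two standard facts. Both are checked by forgetting the differentials and writing $Y=X\oplus C$.

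- **(F1)** $\Lambda^kY$ has a degreewise split filtration by subcomplexes, beginning with $\Lambda^kX$, whose quotients are $\Lambda^{k-i}X\otimes\Lambda^iC$ for $0\le i\le k$.
- **(F2)** The following Koszul sequence of complexes is exact:
$$0\to S^kX\to S^{k-1}X\otimes Y\to\dots\to X\otimes\Lambda^{k-1}Y\to\Lambda^kY\to\Lambda^kC\to0 .$$

The next lemma is a form of the Gillet–Soulé eigenvalue formula.

**Lemma 3.1.** *Let $C$ and $Z$ be free complexes, where $C$ has homology of finite length. Then*
$$\chi(C\otimes Z)=\operatorname{rk}Z\cdot\chi(C),\qquad\chi(C^*)=-\chi(C),$$
$$\chi(\Lambda^2C)=-16\,\chi(C),\qquad\chi(\Lambda^3C)=81\,\chi(C).$$

*Proof.* The first formula follows by filtering $Z$ by its terms. In particular, $\chi$ vanishes on the tensor product of two complexes with homology of finite length.

By (F1), the function $C\mapsto\chi(\Lambda^kC)$ is therefore additive on degreewise split exact sequences. So is $C\mapsto\chi(C^*)$, and both are homotopy invariant. Since $R$ is regular, the Grothendieck group of free complexes with homology of finite length is generated by the Koszul complex $K$ on a regular system of parameters. It suffices to treat $C=K$.

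We have $\chi(K)=1$ and $K^*\cong\Sigma^{-5}K$, which gives the second formula. Split the permutation representation of $\mathfrak S_k$ as $\mathbf 1\oplus\mathrm{std}$. Then
$$K^{\otimes k}\cong K\otimes{\textstyle\bigwedge}^\bullet(\mathrm{std}^{\oplus5})$$
equivariantly, with zero differential on the second factor. The determinant $\det(1-\sigma\mid\mathrm{std})$ equals $k$ if $\sigma$ is a $k$-cycle, and is $0$ otherwise. Computing the multiplicity of the sign representation over $\mathbb Z[1/6]$ gives
$$\chi(\Lambda^kK)=\frac1{k!}\sum_\sigma\operatorname{sgn}(\sigma)\det(1-\sigma\mid\mathrm{std})^5=(-1)^{k-1}k^4.\qquad\square$$

### 3.2. Models

A *model* of a vector bundle $\mathcal X$ on $U$ is a free complex $X$ such that $H_i(X)$ has finite length for $i\ne0$ and $H_0(X)$ restricts to $\mathcal X$ on $U$.

At each point of $U$, a model is homotopy equivalent to a free module in degree $0$. So tensor products, duals and exterior powers of models are models of the corresponding bundles. Every bundle has a model, namely a finite free resolution of the reflexive module $\Gamma(U,\mathcal X)$.

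The natural map $\eta:H_0(X)\to\Gamma(U,\mathcal X)$ has kernel and cokernel of finite length. Define
$$\nu(X)=\sum_{i\ne0}(-1)^i\ell H_i(X)+\ell(\ker\eta)-\ell(\operatorname{coker}\eta).$$
For $q=1,2,3$, the length $h^q(\mathcal X)=\ell H^q(U,\mathcal X)$ is finite. Put
$$\epsilon(\mathcal X)=-h^1(\mathcal X)+h^2(\mathcal X)-h^3(\mathcal X).$$

**Lemma 3.2.** *Let $X$ and $Y$ be models of isomorphic bundles of rank $r$, and put $\delta=\nu(Y)-\nu(X)$. For every model $Z$,*
$$\begin{aligned}
\nu(Y\otimes Z)-\nu(X\otimes Z)&=\operatorname{rk}Z\cdot\delta,\\
\nu(Y^*)-\nu(X^*)&=-\delta,\\
\nu(\Lambda^2Y)-\nu(\Lambda^2X)&=(r-16)\,\delta,\\
\nu(\Lambda^3Y)-\nu(\Lambda^3X)&=\Big(\tbinom r2-16r+81\Big)\delta .
\end{aligned}$$

*Proof.* Resolve the diagram $X\leftarrow\tau_{\ge0}X\to\Gamma(U,\mathcal X)$ by free complexes, and do the same for $Y$. This joins $X$ to $Y$ by a zigzag of chain maps between models, each a quasi-isomorphism on $U$. The formulas are additive along a zigzag, so we may assume that there is one such map $\phi:X\to Y$.

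For any map $\phi$ of this kind, the long exact homology sequence gives
$$\chi(\operatorname{cone}\phi)=\nu(Y)-\nu(X).\tag{1}$$
In degree $0$ one uses that $\ell(\operatorname{coker})-\ell(\ker)$ is additive along the composition $H_0(X)\to H_0(Y)\to\Gamma(U,\mathcal X)$.

Replacing $Y$ by the mapping cylinder, we may assume that $\phi$ is a degreewise split inclusion. Its quotient $C$ has $\chi(C)=\delta$. Now apply (1) to $\phi\otimes Z$, $\phi^*$ and $\Lambda^k\phi$, and use (F1) and Lemma 3.1. $\square$

**Lemma 3.3.** *Let $X$ be a model of $\mathcal X$.*

*(a) If $X_i=0$ for $i>0$, then $H_{-q}(X)\cong H^q(U,\mathcal X)$ for $0\le q\le3$. Consequently*
$$\nu(X)=\epsilon(\mathcal X)+\sum_{q\ge4}(-1)^q\,\ell H_{-q}(X).$$

*(b) We have $h^q(\mathcal X^*)=h^{4-q}(\mathcal X)$ for $q=1,2,3$, and*
$$\nu(X)+\nu(X^*)=\epsilon(\mathcal X)=\epsilon(\mathcal X^*).$$

*Proof.* (a) Use the hypercohomology spectral sequence of $X|_U$, together with $H^0(U,\mathcal O)=R$ and $H^q(U,\mathcal O)=0$ for $1\le q\le3$.

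(b) By Lemma 3.2, the sum $\nu(X)+\nu(X^*)$ does not depend on the model. So let $X$ be the minimal free resolution of $\Gamma=\Gamma(U,\mathcal X)$. Then $\nu(X)=0$, and $X$ has length at most $3$ because $\operatorname{depth}\Gamma\ge2$.

Part (a) gives $\nu(X^*)=\epsilon(\mathcal X^*)$ and $H^q(U,\mathcal X^*)\cong\operatorname{Ext}^q(\Gamma,R)$ for $q=1,2,3$. By local duality, this module is Matlis dual to $H_{\mathfrak m}^{5-q}(\Gamma)=H^{4-q}(U,\mathcal X)$. $\square$

### 3.3. An identity for bundles of rank four

**Proposition 3.4.** *If $X$ is a model of a bundle $\mathcal X$ of rank $4$, then*
$$\nu(X)+2\nu(\Lambda^2X)+\nu(\Lambda^3X)=\epsilon(\mathcal X)+\epsilon(\Lambda^2\mathcal X).$$

*Proof.* **Step 1: Adams operations.** Let $\mathsf K$ be the Grothendieck ring of isomorphism classes of models, with relations coming from direct sums only. Let $\mathsf K_U$ be the analogous ring of vector bundles on $U$. The function $\nu$ extends additively to $\mathsf K$. In both rings put
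$$\psi^2[Y]=[Y]^2-2[\Lambda^2Y],\qquad\psi^3[Y]=[Y]^3-3[Y][\Lambda^2Y]+3[\Lambda^3Y].$$

These formulas define commuting ring endomorphisms that preserve rank. To see this, note that $R$ is an algebra over a ring $\mathfrak o$ which is either $\mathbb Q$ or $\mathbb Z_{(p)}$ with $p\ge5$. After negative terms are moved to the other side, each required identity compares two functors of one or two variables built from $\oplus,\otimes,\Lambda^2,\Lambda^3$.

The homogeneous parts of these functors are sums of images of idempotents acting on tensor powers. They thus correspond to projective modules over $\mathfrak o[\mathfrak S_d]$ or $\mathfrak o[\mathfrak S_d\times\mathfrak S_{d'}]$. The two sides have the same character, because the identities hold for symmetric functions. Projective modules over these group rings with the same character are isomorphic; for $\mathbb Z_{(p)}$ this is Swan's theorem [CR, (32.1)]. This proves the claim.

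The same principle gives
$$\Lambda^2(\Lambda^2\mathcal X)\oplus\Lambda^4\mathcal X\cong\mathcal X\otimes\Lambda^3\mathcal X.\tag{2}$$

Let $\mathsf N$ be the kernel of the restriction map $\mathsf K\to\mathsf K_U$. Since every bundle has a model, each element of $\mathsf N$ is a difference of two models of isomorphic bundles. Lemma 3.2 then gives
$$\nu(zu)=\operatorname{rk}z\cdot\nu(u),\qquad\nu(\psi^2u)=32\,\nu(u),\qquad\nu(\psi^3u)=243\,\nu(u)\tag{3}$$
for all $u\in\mathsf N$ and $z\in\mathsf K$.

**Step 2: two elements of $\mathsf N$.** Put $x_k=[\Lambda^kX]$, $x_k'=[\Lambda^kX^*]$ and $y=x_1-x_1'$. Since $\det\mathcal X$ is trivial, $\Lambda^k\mathcal X\cong\Lambda^{4-k}\mathcal X^*$. Hence
$$u=x_2-x_2'\qquad\text{and}\qquad v=x_3-x_3'+y$$
lie in $\mathsf N$. By Lemma 3.3(b),
$$\nu(u)=2\nu(\Lambda^2X)-\epsilon(\Lambda^2\mathcal X),\qquad\nu(v)=2\nu(X)+2\nu(\Lambda^3X)-2\epsilon(\mathcal X).$$
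So we must prove that $\nu(v)=-2\nu(u)$.

Direct expansion gives $\psi^2y=Py-2u$ and $\psi^3y=Qy+w$, where
$$P=x_1+x_1',\qquad Q=x_1^2+x_1x_1'+x_1'^2-3x_2-3,\qquad w=3v-3x_1'u\in\mathsf N.$$
Here $\operatorname{rk}P=8$ and $\operatorname{rk}Q=27$. Put $T=\psi^3(P)\,Q-\psi^2(Q)\,P$. The equation $\psi^3\psi^2y=\psi^2\psi^3y$ becomes
$$Ty+\psi^3(P)\,w-\psi^2w=2\psi^3u-2\psi^2(Q)\,u.\tag{4}$$

**Step 3: $T$ lies in $\mathsf N$.** Let $\mathbb Z[e_1,e_2,e_3]$ be the character ring of $SL_4$, with its usual Adams operations. Define a ring map $\theta$ from it to $\mathsf K_U$ by $\theta(e_k)=[\Lambda^k\mathcal X]$.

Since $\theta(e_1)=[\mathcal X]$ and $\theta(e_3)=[\mathcal X^*]$, the map $\theta$ commutes with $\psi^2$ and $\psi^3$ on $e_1$ and $e_3$. By (2) it commutes with $\psi^2$ on $e_2$, and hence with $\psi^2$ everywhere.

Put
$$\bar y=e_1-e_3,\qquad\bar P=e_1+e_3,\qquad\bar Q=e_1^2+e_1e_3+e_3^2-3e_2-3.$$
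The image of $T$ in $\mathsf K_U$ is then $\theta(\bar T)$, where $\bar T=\psi^3(\bar P)\bar Q-\psi^2(\bar Q)\bar P$. In the character ring we have $\psi^2\bar y=\bar P\bar y$ and $\psi^3\bar y=\bar Q\bar y$, so $\bar T\bar y=0$. That ring is a domain, so $\bar T=0$.

**Step 4: conclusion.** Since $T\in\mathsf N$ and $\operatorname{rk}y=0$, formula (3) gives $\nu(Ty)=0$. Applying $\nu$ to (4) yields
$$(8-32)\,\nu(w)=2(243-27)\,\nu(u),$$
that is, $\nu(w)=-18\nu(u)$. By its definition, $w$ also satisfies $\nu(w)=3\nu(v)-12\nu(u)$. Hence $\nu(v)=-2\nu(u)$. $\square$

## 4. Codimension five

Let $M$ have finite length $\lambda>0$, with minimal resolution $F$. Let $\mathcal E$ be the bundle on $U$ defined by $\ker\partial_2=\operatorname{im}\partial_3$. It has rank $r_3$ and two models:
$$A=(F_2\to F_1\to F_0)\ \text{ in degrees }0,-1,-2,$$
$$B=(F_5\to F_4\to F_3)\ \text{ in degrees }2,1,0.$$
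By Lemma 3.3(a), $\Gamma(U,\mathcal E)=\ker\partial_2$, and
$$\nu(A)=\epsilon(\mathcal E)=\lambda,\qquad\nu(B)=0 .$$

**Proposition 4.1.** *We have $r_3\ge4$.*

*Proof.* The complexes $\Lambda^2A$ and $\Lambda^2B^*$ lie in degrees $-4,\dots,0$. Lemma 3.3(a) gives
$$\nu(\Lambda^2A)\ge\epsilon(\Lambda^2\mathcal E),\qquad\nu(\Lambda^2B^*)\ge\epsilon(\Lambda^2\mathcal E^*).$$
By Lemma 3.3(b), the second inequality says that $\nu(\Lambda^2B)\le0$. Lemma 3.2 now gives
$$\epsilon(\Lambda^2\mathcal E)\le\nu(\Lambda^2A)-\nu(\Lambda^2B)=(r_3-16)\lambda .$$
If $r_3\le3$, the right side is negative. But then $\Lambda^2\mathcal E$ is $0$, $\mathcal O$ or $\mathcal E^*$, so the left side is $0$ or $\lambda$. $\square$

For a complex $C$ in nonnegative degrees whose homology has finite length in degrees at most $k$, put
$$\chi_{\le k}(C)=\sum_{i\le k}(-1)^{k-i}\,\ell H_i(C).$$
Then $\chi_{\le k}(\Sigma C)=\chi_{\le k-1}(C)$. For an exact triangle $C'\to C\to C''\to\Sigma C'$ of such complexes,
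$$\chi_{\le k}(C)\le\chi_{\le k}(C')+\chi_{\le k}(C''),\tag{5}$$
because the difference is the length of $\ker(H_kC'\to H_kC)$. Define
$$\gamma_2=\chi_{\le1}(\Lambda^2F),\qquad\gamma_3=\chi_{\le2}(\Lambda^3F).$$
For example, the residue field has $(\lambda,\gamma_2,\gamma_3)=(1,5,15)$.

**Proposition 4.2.** *If $r_3=4$, then $\gamma_3\le2\gamma_2-\lambda$.*

*Proof.* We have $\Sigma^{2k}\Lambda^kA=\Lambda^k(F_{\le2})$. This is a subcomplex of $\Lambda^kF$, and the two agree in degrees at most $2$. So they have the same $H_0$ and $H_1$, and $H_2(\Lambda^k(F_{\le2}))$ surjects onto $H_2(\Lambda^kF)$.

Put $\mathcal G=\Lambda^2\mathcal E$ and $t_i=\ell H_i(\Lambda^2F)$, so that $\gamma_2=t_1-t_0$. Since $\Lambda^3\mathcal E\cong\mathcal E^*$, we have $\epsilon(\Lambda^3\mathcal E)=\lambda$. Lemma 3.3(a) gives
$$h^3(\mathcal G)=t_1,\qquad\nu(\Lambda^2A)=\epsilon(\mathcal G)+t_0,\qquad\nu(\Lambda^3A)\ge\lambda+\gamma_3 .$$
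Substituting into Proposition 3.4 with $X=A$, we get
$$\gamma_3\le-\epsilon(\mathcal G)-2t_0-\lambda .$$
Finally $\mathcal G\cong\mathcal G^*$, so $h^1(\mathcal G)=h^3(\mathcal G)=t_1$ by Lemma 3.3(b). Thus $-\epsilon(\mathcal G)\le2t_1$. $\square$

**Proposition 4.3.** *If $r_2=5$, then $\gamma_2\ge5\lambda$ and $\gamma_3\ge5\gamma_2-10\lambda$.*

*Proof.* Let $D=(F_1\to F_0)\subset F$. The hypothesis says that $\beta_1-\beta_0=5$. The complex $S^kD$ has the term $\Lambda^iF_1\otimes S^{k-i}F_0$ in degree $i$.

**Step 1: $\chi_{\le1}(S^kD)=0$ for $k=2,3$.** We use the Eagon–Northcott family of complexes $\mathcal C^k(\varphi)$ attached to a $\beta_0\times(\beta_0+5)$ matrix $\varphi$ [Ei, §A2.6, Theorem A2.10]. For $k=2,3$ they have the following properties:

- They have length $6$ and commute with base change.
- They are acyclic when the ideal of maximal minors of $\varphi$ has grade $6$.
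- The complex $\mathcal C^k(\partial_1)$ agrees with $S^kD$ in degrees at most $k$.

Let $\Phi$ be a matrix of $s=\beta_0\beta_1$ indeterminates, and let $R'=R[\Phi]_{(\mathfrak m,\Phi)}$. Then $\mathcal C^k(\Phi)$ resolves a perfect $R'$-module $L$ of grade $6$. So $L$ is Cohen–Macaulay of dimension $s-1$.

The $s$ entries $\mathbf z$ of $\Phi-\partial_1$ form a regular sequence on $R'$ with quotient $R$. Hence the homology of $\mathcal C^k(\partial_1)$ is the Koszul homology $H_\bullet(\mathbf z;L)$. It has finite length, because $L/\mathbf zL=\operatorname{Sym}^kM$.

Since $\operatorname{depth}L=s-1$, this Koszul homology vanishes in degrees at least $2$. Since $s>\dim L$, its Euler characteristic is zero by Serre's theorem [BH, §4.7]. Thus $H_0$ and $H_1$ have the same length, as claimed.

**Step 2: the bound on $\gamma_2$.** Since $F$ is quasi-isomorphic to $M$,
$$\chi_{\le1}(D\otimes F)=5\lambda,\qquad\chi_{\le2}(S^2D\otimes F)=\operatorname{rk}(S^2D)\,\lambda=10\lambda .$$
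By (F2) there is an exact sequence
$$0\to S^2D\to D\otimes F\to\Lambda^2F\to\Lambda^2(F/D)\to0 .$$
Its last term vanishes in degrees below $4$. So (5) and Step 1 give $5\lambda\le\gamma_2$.

**Step 3: the bound on $\gamma_3$.** By (F2) there is also an exact sequence
$$0\to S^3D\to S^2D\otimes F\to D\otimes\Lambda^2F\to\Lambda^3F\to\Lambda^3(F/D)\to0 .$$
Its last term vanishes in degrees below $6$. Let $J$ be the cokernel of $S^3D\to S^2D\otimes F$. The triangle $S^2D\otimes F\to J\to\Sigma S^3D$ and Step 1 give $\chi_{\le2}(J)\le10\lambda$. Applying (5) again,
$$\chi_{\le2}(D\otimes\Lambda^2F)\le10\lambda+\gamma_3 .$$
On the other hand, tensoring the triangle $D\to\Sigma F_1\to\Sigma F_0$ with $\Lambda^2F$ gives
$$\beta_1\gamma_2\le\chi_{\le2}(D\otimes\Lambda^2F)+\beta_0\gamma_2 .$$
Therefore $5\gamma_2\le10\lambda+\gamma_3$. $\square$

*Proof of Theorem 1.* We may assume that $\dim R=5$ and that $M$ has finite length. The dual of $F$ is, up to shift, the minimal resolution of the finite length module $\operatorname{Ext}^5(M,R)$. So it suffices to bound $\beta_0,\beta_1,\beta_2$.

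Clearly $\beta_0\ge1$. The maximal minors of $\partial_1$ generate an $\mathfrak m$-primary ideal, and the height of this ideal is at most $\beta_1-\beta_0+1$. Hence $r_2=\beta_1-\beta_0\ge4$ and $\beta_1\ge5$. For $\beta_2=r_2+r_3$ there are three cases.

- If $r_2=4$, the Buchsbaum–Rim complex of $\partial_1$ is the minimal resolution of $M$ [Ei, Theorem A2.10]. Then $\beta_2=\binom{\beta_0+4}{3}\ge10$.
- If $r_2\ge6$, then $\beta_2\ge10$ by Proposition 4.1.
- If $r_2=5$, then by Proposition 4.1 we need only exclude $r_3=4$. In that case Propositions 4.2 and 4.3 give
$$5\gamma_2-10\lambda\le\gamma_3\le2\gamma_2-\lambda .$$
So $\gamma_2\le3\lambda$, contradicting $\gamma_2\ge5\lambda$. $\square$

## 5. Pure resolutions

For integers $0=d_0<d_1<\dots<d_s$, the normalized pure diagram of type $(d_0,\dots,d_s)$ has the entry
$$\pi_i=\frac{d_1\cdots d_s}{\prod_{k\ne i}|d_k-d_i|}$$
in position $(i,d_i)$. We use two known results.

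- A Cohen–Macaulay module with a pure resolution of this type has $\beta_i=\beta_0\pi_i$ [HK].
- If $I$ has height $c$, the graded Betti table of $S/I$ is a convex combination of normalized pure diagrams with $s\ge c$ [ES, BS].

**Lemma 5.1.** *Let $1\le c\le s$. Suppose that $d_q-d_p\le\delta_{q-p}$ for all $0\le p<q\le c$. Then, for $0\le j<c$,*
$$\sum_{i\le j}(-1)^{j-i}\pi_i\ \ge\ \binom{c-1}{j}\,\frac{d_1\cdots d_c}{\delta_1\cdots\delta_c}.$$

*Proof.* For $p\le j\le q$, put
$$W(p,q)=\sum_{i=p}^{j}(-1)^{j-i}\prod_{p\le k\le q,\ k\ne i}|d_k-d_i|^{-1},$$
and put $W(j+1,q)=0$. Then $W(j,j)=1$. For $p<j$ we have $W(p,j)=0$, since it is a divided difference of a constant function.

Writing $d_q-d_p=(d_q-d_i)+(d_i-d_p)$ in each term gives
$$(d_q-d_p)\,W(p,q)=W(p,q-1)+W(p+1,q)\qquad(p\le j<q).$$
Hence all $W(p,q)$ are nonnegative. Induction on $q-p$ and Pascal's rule give
$$W(p,q)\ge\binom{q-p-1}{j-p}\frac1{\delta_1\cdots\delta_{q-p}}\qquad(p\le j<q\le c).$$
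The recursion also gives $d_qW(0,q)\ge W(0,q-1)$ for $q>c$. The sum in the lemma equals $d_1\cdots d_s\,W(0,s)$, so it is at least $d_1\cdots d_c\,W(0,c)$. $\square$

*Proof of Theorem 3.* Let $F_i$ be generated in degree $d_i$ for $i\le c$. We claim that
$$d_{a+b}\le d_a+d_b\qquad\text{whenever }a+b\le c.$$
The argument uses comparison with a Koszul complex, as in [BE]. Related subadditivity results appear in [EHU].

Choose a homogeneous regular sequence $\mathbf f=f_1,\dots,f_c$ in $I$. Write its Koszul complex as $K=K'\otimes K''\otimes K'''$, where the factors are the Koszul complexes on $a$, $b$ and $c-a-b$ of the elements. Choose homogeneous chain maps from each factor to $F$, and a homogeneous chain map $\mu:F\otimes F\to F$, all equal to the identity of $S$ in homological degree $0$.

Composing with $\mu\circ(\mu\otimes1)$ gives a chain map $K\to F$ that lifts $S/(\mathbf f)\to S/I$. Its top component $K_c\to F_c$ is zero if $\mu$ vanishes on $F_a\otimes F_b$. For degree reasons, this happens when $d_{a+b}>d_a+d_b$.

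But $\operatorname{Ext}^c(S/I,S)$ is nonzero, and it injects into $\operatorname{Ext}^c(S/(\mathbf f),S)$ because $\operatorname{Ext}^{c-1}(I/(\mathbf f),S)=0$. So the top component is nonzero, which proves the claim.

Every pure diagram in the decomposition of the Betti table of $S/I$ has a type beginning with $0,d_1,\dots,d_c$. By the claim, Lemma 5.1 applies to each of them with $\delta_k=d_k$. Taking the convex combination gives
$$r_{j+1}=\sum_{i\le j}(-1)^{j-i}\beta_i\ge\binom{c-1}j.\qquad\square$$

*Proof of Theorem 4.* After extending the field and cutting by general linear forms, we may assume that $S$ has $n$ variables and $M$ has finite length. Let $d_i$ denote the given degrees. Put
$$m=n-1,\qquad b=m-a,\qquad\rho=\beta_0\Big/\binom{N+a}a .$$
The formula $\beta_i=\beta_0\pi_i$ gives
$$\beta_0\,d_1\cdots d_n=\rho\prod_{k=1}^n(N+k),\qquad\beta_a=\rho\binom{N+n}a,\qquad\beta_n=\rho\binom{N+b}b .$$
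We will prove that $\rho\ge1$. The strong form of (BEH) then follows from Lemma 5.1 with $\delta_k=N+k$. Equality $\rho=1$ holds for the $a$-th symmetric power of the cokernel of a generic $(N+1)\times(N+n)$ matrix, which is resolved by $\mathcal C^a$.

If $a=0$ or $b=0$, then $\rho$ is $\beta_0$ or $\beta_n$, and we are done. So assume $a,b\ge1$.

**Step 1: a vanishing statement.** Let $\mathcal E$ be the bundle on $\mathbb P^m$ defined by $\operatorname{im}\partial_{a+1}$, and put $e=N+a$. The bundle $\mathcal E$ has a right resolution by $F_a,\dots,F_0$ and a left resolution by $F_n,\dots,F_{a+1}$.

Tensoring these two resolutions represents $\mathcal E\otimes\mathcal E(e)$ by a complex of sums of line bundles $\mathcal O(a-i-i')$, where $0\le i\le a<i'\le n$. Only the term with $(i,i')=(a,n)$ has any cohomology. Thus $\mathcal E\otimes\mathcal E(e)$ has cohomology only in degree $a$, of dimension $\beta_a\beta_n$.

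We claim that $\Lambda^2\mathcal E(e)$ also has cohomology only in degree $a$. In characteristic other than $2$ it is a direct summand, so this is clear. In characteristic $2$, use the Frobenius map $\mathrm{Fr}$ and the exact sequences
$$0\to\Lambda^2\mathcal E\to\mathcal E\otimes\mathcal E\to S^2\mathcal E\to0,\qquad0\to\mathrm{Fr}^*\mathcal E\to S^2\mathcal E\to\Lambda^2\mathcal E\to0 .$$
The terms of the right resolution of $(\mathrm{Fr}^*\mathcal E)(e)$ have only $H^0$, since $e-2i\ge-m$ for $i\le a$. The terms of its left resolution have only $H^m$, since $e-2d_i<0$ for $i>a$. So $(\mathrm{Fr}^*\mathcal E)(e)$ has only $H^a$. For $q\ne a-1,a$, the two sequences now give
$$h^q(\Lambda^2\mathcal E(e))=h^q(S^2\mathcal E(e))=h^{q+1}(\Lambda^2\mathcal E(e)),$$
and the claim follows.

**Step 2: Euler characteristics.** In $K_0(\mathbb P^m)$, the operation $\psi^2[\mathcal E]=[\mathcal E\otimes\mathcal E]-2[\Lambda^2\mathcal E]$ is additive and sends $[\mathcal O(-i)]$ to $[\mathcal O(-2i)]$. Let $H_M$ be the Hilbert series of $M$. Step 1 and the two degree bounds just used give
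$$\beta_a\beta_n\ \ge\ (-1)^a\chi\big((\psi^2\mathcal E)(e)\big)=\sum_{i=0}^n(-1)^i\beta_i\dim S_{e-2d_i}=[t^e]\,(1+t)^nH_M(t^2).\tag{6}$$

The module $M$ lives in degrees $0,\dots,N$. For $-b\le d\le N+a$, the dimension of $M_d$ equals $\sum_{i\le a}(-1)^i\beta_i\binom{d-i+m}{m}$. This is a polynomial in $d$ of degree at most $m$. It vanishes at $-b,\dots,-1$ and at $N+1,\dots,N+a$. Therefore
$$\dim M_d=\rho\binom{N-d+a}a\binom{d+b}b\qquad(0\le d\le N).$$
So the right side of (6) is $\rho\,\sigma_N$, where
$$\sigma_N=\sum_{d=0}^N\binom{N-d+a}a\binom{d+b}b\binom n{N+a-2d}.$$

**Step 3: evaluating $\sigma_N$.** For small real $w$, the substitution $t=(x+w)/(1+wx)$ gives
$$\sum_{N\ge0}\sigma_Nw^N=\frac1{2\pi\sqrt{-1}}\oint_{|t|=1}\frac{(1+t)^n\,dt}{(t-w)^{a+1}(1-wt)^{b+1}}=\frac{1}{(1-w)^n}\,[x^a]\frac{(1+x)^n}{1+wx}.$$
Hence
$$\sigma_N=\sum_{i\ge0}(-1)^i\binom n{b+1+i}\dim S_{N-i}.$$
By exactness of the Koszul complex, this is the dimension of the cokernel of
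$$\Lambda^{b+2}S_1\otimes S_{N-1}\to\Lambda^{b+1}S_1\otimes S_N.$$
That dimension is $\beta_{b+1}(S/\mathfrak m^{N+1})=\binom{N+n}a\binom{N+b}b$. Inequality (6) therefore reads $\rho^2\sigma_N\ge\rho\,\sigma_N$, so $\rho\ge1$. $\square$
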